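\documentclass[reqno, 11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\bom}{\overline{\omega}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\Bm}{(\mathcal{B},\mu)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Park}{Park}

\title{Minimality of the Shi and Catalan arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

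\begin{document}

\begin{abstract}
The generalized Pak-Stanley labeling maps the regions of a deformation of the braid arrangement onto a set of parking functions, and so bounds their number from below. We construct a linear counterpart of this surjection for every real hyperplane arrangement. Its target is an algebra that depends only on the multiset of directions of the hyperplanes. When the directions form a free multiarrangement with exponents $d_1,\ldots,d_\ell$, we deduce that there are at least $\prod_i(d_i+1)$ regions, with equality exactly for free arrangements. In particular, for every Weyl group, the $m$-Shi and $m$-Catalan arrangements have the fewest regions among all deformations with the same number of hyperplanes in each direction. We also show that they are the only minimizers in types $A$, $D$ and $E$, and that the corresponding bounds are never attained in types $H_3$ and $H_4$.
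\end{abstract}

\maketitle

\section{Introduction}

A finite set of affine hyperplanes in $\R^\ell$, or \emph{arrangement}, cuts the space into convex \emph{regions}. Suppose that each hyperplane may slide parallel to itself, without two hyperplanes merging. The number of regions is largest in generic position. Its smallest value is much harder to find, because it depends on how many coincidences can be forced at the same time. This minimum is our subject.

For deformations of the braid arrangement, whose hyperplanes have the form $x_i-x_j=s$, a lower bound comes from parking functions. Pak and Stanley labeled the regions of the $m$-Shi arrangement bijectively by the $(mn+1)^{n-1}$ $m$-parking functions of length $n$~\cite{Sta96,Sta98}. Hopkins and Perkinson~\cite{HP} and Mazin~\cite{Maz} extended this labeling to a surjection from the regions of any deformation onto the parking functions of a directed multigraph. The multigraph records how many hyperplanes lie on each side of a base point. For instance, if some point has exactly $m$ hyperplanes of each direction on either side, then there are at least $(mn+1)^{n-1}$ regions. Mazin and Miller~\cite{MM} determined when the labeling is bijective for central arrangements, and Bernardi and Goregaokar~\cite{BG} did so for transitive arrangements. The labeling assigns each hyperplane $x_i-x_j=s$ to one of the two indices $i,j$, so the method is tied to type $A$, and the bound it gives varies with the position of the hyperplanes.

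A second line of work compares an arrangement with its \emph{multiarrangement of directions}, which is obtained by moving every hyperplane to the origin and keeping track of multiplicities. Both objects have a characteristic polynomial~\cite{ATW}, with coefficients $\pm b_j$ and $\pm\sigma_j$ respectively. Yoshinaga~\cite{Y05} proved $b_2\geq\sigma_2$ in the plane, and Abe~\cite{Abe1} studied this inequality as a statement about the least number of regions. Abe and Yoshinaga~\cite{AY} proved $b_2\geq \sigma_2$ in every dimension. In~\cite{Abe2}, Abe took up the question of whether $b_j\geq\sigma_j$ for all $j$, a special case of which asks whether free arrangements minimize the number of regions. He answered it positively under the homological hypothesis that both objects are \emph{tame}. This hypothesis bears on the competing arrangement, so it does not determine the minimum over all positions.

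In this paper, we attach to every real multiarrangement a finite-dimensional graded algebra, which we call its \emph{parking algebra}. We show that for every arrangement the space of functions on the regions, suitably graded, maps onto the parking algebra of the directions (Theorem~\ref{thm:surj}). This \emph{parking map} is linear and does not label individual regions, but it bounds their number in the way Mazin's surjection does.

When the multiarrangement of directions is free, we prove that $b_j\geq\sigma_j$ for all $j$ with no hypothesis on the arrangement, and that the parking map is bijective if and only if the arrangement is free (Theorem~\ref{thm:free}). Thus free arrangements always minimize the number of regions. For non-free directions the inequality $b_j\geq\sigma_j$ can fail, as we show in Example~\ref{ex:ER}. To state what these results give for reflection groups, we need some notation.

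\begin{notation}
Let $W$ be an irreducible finite reflection group acting on $\R^\ell$, with Coxeter number $h$ and exponents $e_1,\ldots,e_\ell$. Let $\Phi$ be a root system for $W$, viewed as a set of linear forms, and let $\Phi^+$ be a set of positive roots. For integers $a,b$ we write $[a;b]=\{a,\ldots,b\}$.
\end{notation}

\begin{definition}
A \emph{$k$-deformation} of type $W$ is an arrangement consisting of the hyperplanes
$$\{x\in\R^\ell\mid \al(x)=s\},\qquad \al\in\Phi^+,\ s\in T_\al,$$
where the $T_\al$ are arbitrary sets of $k$ real numbers.
\end{definition}

For a crystallographic root system, the \emph{$m$-Shi arrangement} is the $2m$-deformation with $T_\al=[-m+1;m]$, and the \emph{$m$-Catalan arrangement} is the $(2m+1)$-deformation with $T_\al=[-m;m]$. We prove in Theorem~\ref{thm:cox} that the number of regions of every $k$-deformation is at least
\begin{equation}\label{eq:bound}
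(mh+1)^\ell\quad\text{if }k=2m,\qquad\qquad \prod_{i=1}^\ell(mh+e_i+1)\quad\text{if }k=2m+1.
\end{equation}
These are the numbers of regions of the $m$-Shi and $m$-Catalan arrangements. In types $A$, $D$, $E$ of rank at least $2$, we show that no other deformation attains the bound, up to similarity. The numbers~\eqref{eq:bound} also make sense for the non-crystallographic groups $H_3$ and $H_4$. For these we show that no $k$-deformation with $k\geq2$ attains them, so in this sense there is no Shi or Catalan arrangement of type $H_3$ or $H_4$.

Several ingredients of the proof come from earlier work. We represent regions by critical points, following Varchenko~\cite{Var}, and we describe these points by logarithmic derivations, following Cohen, Denham, Falk and Varchenko~\cite{CDFV}. For free directions, the parking algebra is the multiarrangement version of the Solomon-Terao algebra of~\cite{AMMN}, whose defining ideal appears in~\cite{ATW}. Critical points were recently used by Cai, Chen, Zeng and Zhang~\cite{CCZZ} to compare the Solomon-Terao and Orlik-Solomon algebras of a central arrangement. Our main step is a linkage argument (Lemma~\ref{lem:key}), which compares an arrangement with its directions without any control of free resolutions.

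The plan is as follows. Section~\ref{sec:bg} collects the definitions and the known results that we use. In Section~\ref{sec:surj}, we define the parking algebra and the parking map. In Section~\ref{sec:free}, we treat free multiarrangements and characterize bijectivity. In Section~\ref{sec:cox}, we prove the bound~\eqref{eq:bound} and study when it is attained.

\section{Background and notation}\label{sec:bg}

Throughout, $\mA$ is an arrangement in the Euclidean space $\R^\ell$. We assume that it is \emph{essential}, meaning that the normal vectors span $\R^\ell$. Any arrangement becomes essential when intersected with the span of its normal vectors, and this does not change the number of regions.

Each $H\in\mA$ is the zero set of a polynomial $f_H=\al_H-s_H$, where $\al_H$ is a linear form and $s_H\in\R$. We use the same form $\al_H$ for parallel hyperplanes. The multiarrangement of directions $\Bm$ consists of the set $\mB=\{\ker\al_H\mid H\in\mA\}$ and of the function $\mu$ that counts the hyperplanes of $\mA$ in each direction. It is the Ziegler restriction of the cone over $\mA$ to the hyperplane at infinity. We set
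$$S=\CC[x_1,\ldots,x_\ell],\qquad Q=\prod_{H\in\mA}\al_H,\qquad q=\tfrac12(x_1^2+\cdots+x_\ell^2).$$

\subsection{Regions and the characteristic polynomial}

We refer to~\cite{OT} for the following facts. The characteristic polynomial of $\mA$ is
$$\chi(\mA,t)=\sum_{C\subseteq\mA,\ \bigcap C\neq\emptyset}(-1)^{|C|}\,t^{\dim\bigcap C}=\sum_{j=0}^\ell(-1)^jb_j(\mA)\,t^{\ell-j},$$
and the numbers $b_j(\mA)$ are positive. Let $R(\mA)$ be the set of regions, $r(\mA)$ their number, and $\beta(\mA)$ the number of bounded regions. Zaslavsky's theorem gives
$$r(\mA)=\sum_jb_j(\mA),\qquad \beta(\mA)=(-1)^\ell\chi(\mA,1).$$
If $\ell=2$, then $b_2(\mA)=\sum_v(n_v-1)$, where $v$ runs over the intersection points and $n_v$ is the number of lines through $v$.

A \emph{flat} is an intersection $X$ of hyperplanes of $\mB$, and its rank $\rk X$ is its codimension. We let $\mA_X$ be the set of hyperplanes of $\mA$ parallel to $X$, viewed as an essential arrangement in $X^\perp$. We let $\mB^X$ be the essential arrangement that $\mB$ induces on $X$. For every flat $Y$, M\"obius inversion gives
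\begin{equation}\label{eq:mob}
t^{\dim Y}=\sum_{X\subseteq Y}\chi(\mB^X,t).
\end{equation}

\subsection{Derivations and freeness}

A derivation is an operator $\theta=\sum_ig_i\partial_i$ with $g_i\in S$, and its degree is the largest degree of the $g_i$. We use the two $S$-modules
\begin{align*}
D(\mA)&=\{\theta\mid f_H\text{ divides }\theta(\al_H)\text{ for all }H\in\mA\},\\
D\Bm&=\{\theta\mid \al_H^{\mu(\ker\al_H)}\text{ divides }\theta(\al_H)\text{ for all }H\in\mA\}.
\end{align*}
If $\theta\in D(\mA)$, then $\theta(\al_H)$ is divisible by the product of the $f_{H'}$ over all $H'$ parallel to $H$. Hence the top-degree component of $\theta$ lies in $D\Bm$.

For a tuple $\eta=(\eta_1,\ldots,\eta_\ell)$ of derivations, let $\det\eta=\det(\eta_i(x_j))$. By taking $\al_H$ as a coordinate, one sees that $\det\eta$ is divisible by $\prod_Hf_H$ if all $\eta_i$ are in $D(\mA)$, and by $Q$ if all $\eta_i$ are in $D\Bm$. In the second case we write
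$$\Delta_\eta=(\det\eta)/Q.$$

The multiarrangement $\Bm$ is \emph{free} if $D\Bm$ has a basis $\theta=(\theta_1,\ldots,\theta_\ell)$ of homogeneous derivations. Their degrees $d_1,\ldots,d_\ell$ are the \emph{exponents}, and they are positive because $\mA$ is essential. We then let $\sigma_j$ be the $j$th elementary symmetric function of the exponents. The arrangement $\mA$ is \emph{free} if its cone, a central arrangement in $\R^{\ell+1}$, is free with all multiplicities equal to $1$.

\begin{theorem}[{\cite{Zie}, \cite[Section 4]{ATW}}]\label{thm:ATW}
Suppose that $\Bm$ is free, with basis $\theta$ and exponents $d_1,\ldots,d_\ell$. Then $\Delta_\theta$ is a nonzero constant, so that $\sum_id_i=|\mA|$. For every flat $X$ the multiarrangement of directions of $\mA_X$ is free. Its exponents $d^X_1,\ldots,d^X_{\rk X}$ satisfy
$$\prod_{i=1}^\ell(t-d_i)=\sum_Xt^{\dim X}\prod_{i=1}^{\rk X}(-d_i^X).$$
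\end{theorem}

\begin{theorem}[{\cite{Zie}, \cite[Theorem 5.1]{AY}}]\label{thm:AY}
Let $\ell\geq2$. If $\mA$ is free, then $\Bm$ is free and $\chi(\mA,t)=\prod_i(t-d_i)$. Conversely, if $\Bm$ is free and $b_2(\mA)=\sigma_2$, then $\mA$ is free.
\end{theorem}

\begin{theorem}[{\cite{Ter}, \cite{Y04}}]\label{thm:Terao}
The multiarrangement of directions of a $k$-deformation of type $W$ is free. Its exponents are $d_i=mh$ if $k=2m$, and $d_i=mh+e_i$ if $k=2m+1$. The $m$-Shi and $m$-Catalan arrangements of a crystallographic root system are free.
\end{theorem}

\subsection{Systems of parameters}

For an ideal $I\subseteq S$, let $\gr I$ be the ideal spanned by the top-degree components of the elements of $I$. The spaces $S/I$ and $S/\gr I$ have the same dimension. We write $I:f=\{g\in S\mid fg\in I\}$.

A \emph{system of parameters} is a tuple $g=(g_1,\ldots,g_\ell)$ of homogeneous polynomials of positive degrees whose only common zero in $\CC^\ell$ is the origin. It is a regular sequence in any order, and $S/(g)$ is a Gorenstein algebra of dimension $\prod_i\deg g_i$ over $\CC$. We need two classical facts.

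\begin{lemma}\label{lem:sop}
Let $g$ be a system of parameters.
\begin{itemize}[noitemsep]
\item[(i)] If $\tilde g_i\in S$ has top-degree component $g_i$ for all $i$, then $\gr(\tilde g_1,\ldots,\tilde g_\ell)=(g)$.
\item[(ii)] If $g'$ is a system of parameters and $g=Mg'$ for a matrix $M$ of homogeneous polynomials, then $(g):\det M=(g')$.
\end{itemize}
\end{lemma}

Part (i) holds because the relations among the $g_i$ are generated by the Koszul relations, which lift to the $\tilde g_i$. Part (ii) is due to Wiebe~\cite{Wie}. It also follows from the transformation law and local duality for residues~\cite[Chapter 5]{GH}.

\section{Surjectivity of the parking map}\label{sec:surj}

In this section, we first select a point in each region and describe the ideal of these points. We then define the parking algebra and compare it with this ideal. We treat all regions ($\eps=1$) and bounded regions ($\eps=0$) together, since the second case is needed in Section~\ref{sec:free}.

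For $\eps\in\{0,1\}$, consider the function and its differential
$$F_\eps=\eps q-\sum_{H\in\mA}\log|f_H|,\qquad \om_\eps=\eps\,dq-\sum_{H\in\mA}\frac{df_H}{f_H}.$$
For $\theta\in D(\mA)$, the contraction $\om_\eps(\theta)=\eps\theta(q)-\sum_H\theta(\al_H)/f_H$ is a polynomial. These polynomials form an ideal $I_\eps$ of $S$.

\begin{lemma}\label{lem:crit}
The function $F_1$ has exactly one critical point in each region. The function $F_0$ has exactly one critical point in each bounded region, and none in the other regions. In both cases $I_\eps$ is the ideal of all polynomials vanishing at these points. In particular,
$$\dim S/I_1=r(\mA)\qquad\text{and}\qquad\dim S/I_0=\beta(\mA).$$
\end{lemma}

\begin{proof}
The Hessian of $F_\eps$ is the quadratic form $v\mapsto\eps|v|^2+\sum_H\al_H(v)^2/f_H^2$, which is positive definite. So each region contains at most one critical point, and this point is nondegenerate. The function $F_\eps$ tends to $+\infty$ at the boundary of a region, and also at infinity if $\eps=1$. This gives the existence statements. If a region contains a ray with direction $v$, then the terms $\al_H(v)/f_H$ are nonnegative on the region and not all zero, so $F_0$ has no critical point there.

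We now determine the zeros of $I_\eps$ in $\CC^\ell$. Suppose first that $f_H(z)=0$ for exactly $n>0$ hyperplanes $H$. Let $G$ be the product of the other $f_H$, and let $\theta=G\sum_i(x_i-z_i)\partial_i$. Then $\theta\in D(\mA)$ and $\om_\eps(\theta)(z)=-nG(z)\neq0$. So $z$ is not a zero of $I_\eps$.

Near any other point $z$, the ideal $I_\eps$ is generated by the coefficients of $\om_\eps$, because $(\prod_Hf_H)\partial_i\in D(\mA)$ for all $i$. Suppose that $\om_\eps$ vanishes at $z$, and let $y\in\R^\ell$ be the imaginary part of $z$. Evaluating $\om_\eps$ at $z$ on the vector $y$ and taking imaginary parts gives
$$\eps|y|^2+\sum_H\frac{\al_H(y)^2}{|f_H(z)|^2}=0.$$
Hence $y=0$, and the zeros of $I_\eps$ are the critical points of $F_\eps$. They are nondegenerate, so $I_\eps$ is a radical ideal.
\end{proof}

We call the critical point $z_R$ of $F_1$ in a region $R$ the \emph{center} of $R$. The algebra $\CC^{R(\mA)}$ of functions on the regions is filtered by the subspaces $\{R\mapsto f(z_R)\mid \deg f\leq d\}$. By Lemma~\ref{lem:crit}, the associated graded algebra is
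$$\gr\CC^{R(\mA)}=S/\gr I_1.$$

The leading parts of $\om_1$ and $\om_0$ at infinity are $\bom_1=dq$ and $\bom_0=-dQ/Q$. They depend only on $\Bm$, and $\bom_\eps(\eta)$ is a polynomial for all $\eta\in D\Bm$. Let $\nu=|\mA|+1$, and let $E\subseteq D\Bm$ be the vector space of degree $\nu$ components of the derivations in $D(\mA)$ of degree at most $\nu$. The next lemma is a variant of an argument in~\cite[Section 2]{ATW}.

\begin{lemma}\label{lem:bpf}
Let $\eps\in\{0,1\}$. For every nonzero $z\in\CC^\ell$ there is $\eta\in E$ such that $\bom_\eps(\eta)(z)\neq0$. Hence there are $\eta_1,\ldots,\eta_\ell\in E$ such that the $\bom_\eps(\eta_i)$ form a system of parameters.
\end{lemma}

\begin{proof}
Let $v$ be the complex conjugate of $z$ if $\eps=1$, and let $v=z$ if $\eps=0$. The set $C=\{H\in\mA\mid\al_H(z)\neq0\}$ is nonempty, and $\al_H(v)=0$ for $H\notin C$. Choose a linear form $L$ with $L(z)\neq0$. The derivation $L^{\nu-|C|}(\prod_{H\in C}f_H)\,\partial_v$ is in $D(\mA)$. Its top-degree component is $\eta=G\partial_v$, where $G=L^{\nu-|C|}\prod_{H\in C}\al_H$. The value of $\bom_\eps(\eta)$ at $z$ is $G(z)\sum_i|z_i|^2$ if $\eps=1$, and $-G(z)|C|$ if $\eps=0$. Both are nonzero.

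So $\bom_\eps(E)$ is a space of forms of the same positive degree with no common zero in $\mathbb{P}^{\ell-1}$. Then $\ell$ general elements of this space have no common zero either.
\end{proof}

\begin{definition}
A tuple $\eta=(\eta_1,\ldots,\eta_\ell)$ of homogeneous elements of $D\Bm$ is \emph{admissible} if $(\eta_1(q),\ldots,\eta_\ell(q))$ is a system of parameters. The \emph{parking algebra} of $\Bm$ is
$$\Park\Bm=S/J,\qquad\text{where }J=\big(\eta_1(q),\ldots,\eta_\ell(q)\big):\Delta_\eta$$
for an admissible tuple $\eta$.
\end{definition}

Admissible tuples exist by Lemma~\ref{lem:bpf}.

\begin{lemma}\label{lem:indep}
The ideal $J$ does not depend on the admissible tuple $\eta$.
\end{lemma}

\begin{proof}
Suppose first that two admissible tuples $\eta,\eta'$ differ in one entry only, say the last. Let $K=(\eta_1(q),\ldots,\eta_{\ell-1}(q))$, $g=\eta_\ell(q)$ and $g'=\eta'_\ell(q)$. Cramer's rule, divided by $Q$, shows that $\Delta_\eta\eta_\ell'-\Delta_{\eta'}\eta_\ell$ is an $S$-linear combination of $\eta_1,\ldots,\eta_{\ell-1}$. So $\Delta_\eta g'\equiv\Delta_{\eta'}g$ modulo $K$. Neither $g$ nor $g'$ is a zero divisor modulo $K$. Hence, for $f\in S$,
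\begin{align*}
f\Delta_\eta\in K+(g)&\iff f\Delta_\eta g'\in K+(gg')\\
&\iff f\Delta_{\eta'}g\in K+(gg')\iff f\Delta_{\eta'}\in K+(g').
\end{align*}
Thus $\eta$ and $\eta'$ give the same ideal.

For arbitrary admissible $\eta,\eta'$, we choose $\zeta_1,\ldots,\zeta_\ell\in E$ one at a time so that $(\zeta_1,\ldots,\zeta_i,\eta_{i+1},\ldots,\eta_\ell)$ and $(\zeta_1,\ldots,\zeta_i,\eta'_{i+1},\ldots,\eta'_\ell)$ are admissible for each $i$. This only requires $\zeta_i(q)$ to be nonzero at finitely many points of $\mathbb{P}^{\ell-1}$, which is possible by Lemma~\ref{lem:bpf}. The first case now shows that $\eta$ and $\eta'$ give the same ideal as $\zeta$.
\end{proof}

We can now state the surjectivity theorem.

\begin{theorem}\label{thm:surj}
For every arrangement $\mA$ one has $\gr I_1\subseteq J$. In other words, if a polynomial vanishes at the centers of all regions, then its top-degree component is zero in the parking algebra. Hence the identity of $S$ induces a surjection of graded algebras
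$$\Lambda:\gr\CC^{R(\mA)}\longrightarrow\Park\Bm,$$
and $r(\mA)\geq\dim\Park\Bm$.
\end{theorem}

We call $\Lambda$ the \emph{parking map}. By Lemma~\ref{lem:indep}, Theorem~\ref{thm:surj} is the case $\eps=1$ of the following lemma.

\begin{lemma}\label{lem:key}
Let $\eps\in\{0,1\}$, and let $\eta_1,\ldots,\eta_\ell\in E$ be such that the forms $g_i=\bom_\eps(\eta_i)$ are a system of parameters. Then $\gr I_\eps\subseteq(g):\Delta_\eta$.
\end{lemma}

\begin{proof}
We may assume that $\Delta_\eta\neq0$. Choose $\tilde\eta_i\in D(\mA)$ with top-degree component $\eta_i$, and set
$$\tilde g_i=\om_\eps(\tilde\eta_i),\qquad\tilde\Delta=\frac{\det\tilde\eta}{\prod_Hf_H}.$$
These are polynomials with top-degree components $g_i$ and $\Delta_\eta$. For every $\theta\in D(\mA)$, Cramer's rule gives
$$\tilde\Delta\,\theta=\sum_{i=1}^\ell\frac{\det(\tilde\eta_1,\ldots,\tilde\eta_{i-1},\theta,\tilde\eta_{i+1},\ldots,\tilde\eta_\ell)}{\prod_Hf_H}\;\tilde\eta_i.$$
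All derivations in this formula are in $D(\mA)$, so the coefficients on the right are polynomials. Applying $\om_\eps$ gives $\tilde\Delta\,I_\eps\subseteq(\tilde g_1,\ldots,\tilde g_\ell)$. We take top-degree components and use Lemma~\ref{lem:sop}(i) to obtain $\Delta_\eta\gr I_\eps\subseteq(g)$.
\end{proof}

\begin{remark}
Multiplication by $\Delta_\eta$ identifies $\Park\Bm$ with an ideal of the Gorenstein algebra $S/(\eta_1(q),\ldots,\eta_\ell(q))$. Moreover $\eta_i(q)=\sum_j\eta_i(x_j)x_j$, so Lemma~\ref{lem:sop}(ii) gives $J:Q=(x_1,\ldots,x_\ell)$. Hence the parking algebra is always a nonzero Gorenstein algebra, and its socle is spanned by $Q$.
\end{remark}

\section{Bijectivity of the parking map for free multiarrangements}\label{sec:free}

In this section, we compute the parking algebra of a free multiarrangement and prove the following theorem.

\begin{theorem}\label{thm:free}
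Let $\mA$ be an arrangement in $\R^\ell$, $\ell\geq2$, whose multiarrangement of directions is free with exponents $d_1,\ldots,d_\ell$. Then
$$r(\mA)\geq\prod_{i=1}^\ell(d_i+1),\qquad\beta(\mA)\geq\prod_{i=1}^\ell(d_i-1),\qquad b_j(\mA)\geq\sigma_j\ \text{ for all }j.$$
Moreover, the following conditions are equivalent:
\begin{itemize}[noitemsep]
\item[(a)] the parking map is bijective, that is, $r(\mA)=\prod_i(d_i+1)$;
\item[(b)] $b_j(\mA)=\sigma_j$ for some $j\in[2;\ell]$;
\item[(c)] $b_2(\mA_X)=d_1^Xd_2^X$ for every flat $X$ of rank $2$;
\item[(d)] $\mA$ is free.
\end{itemize}
\end{theorem}

The case $j=2$ and the equivalence of (c) and (d) are due to Abe and Yoshinaga~\cite{AY}. Together with Theorem~\ref{thm:AY}, the theorem gives the minimality of free arrangements.

\begin{cor}
Let $\mA$ be a free arrangement, and let $\mA'$ be an arrangement with the same number of hyperplanes as $\mA$ in each direction. Then $r(\mA')\geq r(\mA)$, with equality if and only if $\mA'$ is free.
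\end{cor}

In the next two lemmas, $\mA$ is an arrangement in any dimension such that $\Bm$ is free, with basis $\theta$ and exponents $d_1,\ldots,d_\ell$.

\begin{lemma}\label{lem:dim}
We have $\Park\Bm=S/(\theta_1(q),\ldots,\theta_\ell(q))$, and this algebra has dimension $\prod_i(d_i+1)$. Furthermore, $\beta(\mA)\geq\prod_i(d_i-1)$.
\end{lemma}

\begin{proof}
Let $\eps\in\{0,1\}$, and take $\eta$ and $g$ as in Lemma~\ref{lem:key}. Write $\eta=M\theta$ for a matrix $M$ of homogeneous polynomials. By Theorem~\ref{thm:ATW}, $\Delta_\eta$ is a nonzero constant multiple of $\det M$. We have $g=Mg'$, where $g_i'=\bom_\eps(\theta_i)$ is homogeneous of degree $d_i+1$ if $\eps=1$, and of degree $d_i-1$ if $\eps=0$. We may assume that these degrees are positive, as the bound on $\beta(\mA)$ is trivial if some $d_i$ equals $1$.

Every common zero of the $g'_i$ is a common zero of the $g_i$, so $g'$ is a system of parameters. Lemma~\ref{lem:sop}(ii) gives $(g):\Delta_\eta=(g')$. For $\eps=1$ this is the first claim. For $\eps=0$, Lemmas~\ref{lem:crit} and~\ref{lem:key} give
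\[\beta(\mA)=\dim S/\gr I_0\geq\dim S/(g')=\prod_i(d_i-1).\qedhere\]
\end{proof}

For a flat $X$, we define
$$\delta_X=\beta(\mA_X)-\prod_{i=1}^{\rk X}(d_i^X-1).$$
Lemma~\ref{lem:dim}, applied to $\mA_X$, shows that $\delta_X\geq0$. One has $\delta_X=0$ if $\rk X\leq1$. If $\rk X=2$, then $\delta_X=b_2(\mA_X)-d_1^Xd_2^X$, because $b_1(\mA_X)=|\mA_X|=d_1^X+d_2^X$. The following identity is a form of the convolution formula for the Tutte polynomial~\cite{KRS}.

\begin{lemma}\label{lem:conv}
For all $j\in[0;\ell]$,
$$b_j(\mA)-\sigma_j=\sum_{\rk X\leq j}\delta_X\,b_{j-\rk X}(\mB^X).$$
\end{lemma}

\begin{proof}
For any function $\gamma$ on the flats, \eqref{eq:mob} gives
\begin{equation}\label{eq:conv}
\sum_Y\gamma(Y)\,t^{\dim Y}=\sum_X\Big(\sum_{Y\supseteq X}\gamma(Y)\Big)\chi(\mB^X,t).
\end{equation}
First let $\gamma(Y)$ be the sum of $(-1)^{|C|}$ over the subsets $C\subseteq\mA$ whose intersection is a translate of $Y$. Such a subset is contained in $\mA_X$ if and only if $Y\supseteq X$. So the left side of~\eqref{eq:conv} is $\chi(\mA,t)$, and the inner sum is $\chi(\mA_X,1)=(-1)^{\rk X}\beta(\mA_X)$.

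Next let $\gamma(Y)=\prod_i(-d_i^Y)$. By Theorem~\ref{thm:ATW}, applied to $\mA$ and to $\mA_X$, the left side is $\prod_i(t-d_i)$ and the inner sum is $\prod_i(1-d_i^X)$. Subtracting the two identities gives
$$\chi(\mA,t)-\prod_i(t-d_i)=\sum_X(-1)^{\rk X}\delta_X\,\chi(\mB^X,t).$$
The lemma follows by comparing the coefficients of $t^{\ell-j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
The first two inequalities follow from Theorem~\ref{thm:surj} and Lemma~\ref{lem:dim}. The third follows from Lemma~\ref{lem:conv}, in which all $\delta_X$ are nonnegative and all $b_{j-\rk X}(\mB^X)$ are positive.

Since $r(\mA)-\prod_i(d_i+1)=\sum_j(b_j(\mA)-\sigma_j)$, (a) implies (b). If (b) holds, then Lemma~\ref{lem:conv} gives $\delta_X=0$ for all flats of rank at most $j$, and (c) follows. If (c) holds, then the same lemma gives $b_2(\mA)=\sigma_2$. By Theorem~\ref{thm:AY} this implies (d), and (d) implies (a).
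\end{proof}

\begin{remark}
The inequalities $b_j\geq\sigma_j$ and the equivalence of (b), (c) and (d) also hold for complex arrangements, since they use only the case $\eps=0$. One replaces $\om_0$ by $-\sum_Hu_H\,df_H/f_H$ with generic weights $u_H\in\CC$. This form has $|\chi(\mA,1)|$ zeros, all nondegenerate, by a theorem of Orlik and Terao~\cite{OT95}. The integers $n$ and $|C|$ in the proofs of Lemmas~\ref{lem:crit} and~\ref{lem:bpf} become sums of weights, which are still nonzero.
\end{remark}

The numbers $\sigma_j$ are defined for every multiarrangement in~\cite{ATW}. We now show that the inequality $b_j\geq\sigma_j$ can fail for non-free directions, in a case where Theorem~\ref{thm:surj} still gives the exact minimum. The cone of the arrangement below is the example of Edelman and Reiner~\cite{ER}, written in other coordinates.

\begin{example}\label{ex:ER}
Let $\mA$ consist of the $14$ planes in $\R^3$ on which one of the forms
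$$y\pm x,\qquad y\pm z,\qquad x\pm z,\qquad 2x$$
equals $0$ or $1$. The first twelve planes form the Shi arrangement of type $A_3$, with characteristic polynomial $(t-4)^3$. On the plane $x=0$ they induce the nine lines $y\in\{0,1\}$, $z\in\{-1,0,1\}$, $y\pm z\in\{0,1\}$, with characteristic polynomial $(t-4)(t-5)$. On the plane $2x=1$ they induce a congruent arrangement. By deletion and restriction,
$$\chi(\mA,t)=(t-4)^3-2(t-4)(t-5)=t^3-14t^2+66t-104,\qquad r(\mA)=185.$$

To compute $D\Bm$, let
$$\theta_x=(3x^2y^2+3x^2z^2+3y^2z^2-x^4)\partial_x+2xy(y^2+3z^2)\partial_y+2xz(z^2+3y^2)\partial_z,$$
and define $\theta_y,\theta_z$ by permuting the variables. We have $\theta_x(x-y)=(x-y)^2(3z^2-x^2-2xy)$ and $\theta_x(y-z)=2x(y-z)^3$. By symmetry and Theorem~\ref{thm:Terao}, these three derivations are a basis for the directions of the first twelve planes. A combination $f_1\theta_x+f_2\theta_y+f_3\theta_z$ lies in $D\Bm$ if and only if $x^2$ divides $yzf_1+2x(zf_2+yf_3)$. This forces $f_1\in(x)$, $f_2\in(x,y)$ and $f_3\in(x,z)$. It follows that $D\Bm$ is generated by
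$$\zeta_0=z\theta_z-2x\theta_x,\qquad\zeta_1=x\theta_y,\qquad\zeta_2=x\theta_z,\qquad\zeta_3=y\theta_y-z\theta_z,$$
with the single relation $y\zeta_1-z\zeta_2-x\zeta_3=0$. So $D\Bm\cong S(-5)\oplus N$, where $N$ has Hilbert series $(3u^5-u^6)/(1-u)^3$, and the Koszul complex gives $N^*\cong N(9)$.

The characteristic polynomial of $\Bm$ is defined as
$$-\lim_{u\to1}\sum_{p=0}^3\operatorname{Hilb}(D^p,u)\,(t(u-1)-1)^p,$$
where $D^0=S$, $D^1=D\Bm$, $D^2\cong(D^1)^*(-14)\cong S(-9)\oplus N(-5)$ and $D^3\cong S(-14)$; see~\cite[Section 2.2]{AY}. The limit equals
$$(t-5)(t^2-9t+21)=t^3-14t^2+66t-105.$$
Hence $b_3(\mA)=104<105=\sigma_3$, and $r(\mA)<\sum_j\sigma_j=186$.

Finally, let $\eta_0,\ldots,\eta_3$ be a general basis of the span of the $\zeta_i$. By Lemma~\ref{lem:bpf} the sextics $g_i=\eta_i(q)$ have no common zero in $\mathbb{P}^2$, so $\eta=(\eta_1,\eta_2,\eta_3)$ is admissible. The relation reads $\sum_iL_i\eta_i=0$, where the $L_i$ span the linear forms. By Cramer's rule, the nonzero linear form $\Delta_\eta$ is proportional to $L_0$. In the two-variable ring $S/(L_0)$, the syzygies of $g_1,g_2,g_3$ form a free module with two generators whose degrees sum to $6$. The linear syzygy $(L_1,L_2,L_3)$ is not a multiple of a constant vector, so these degrees are $1$ and $5$. Thus $S/(g_1,g_2,g_3,L_0)$ has Hilbert series $(1-3u^6+u^7+u^{11})/(1-u)^2$ and dimension $31$. This gives
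$$\dim\Park\Bm=6^3-31=185.$$
So the parking map of $\mA$ is bijective, and $185$ is the least number of regions of an arrangement with two planes in each of these seven directions.
\end{example}

\section{Bijectivity of the parking map for deformations of Coxeter arrangements}\label{sec:cox}

In this section, we apply Theorem~\ref{thm:free} to $k$-deformations.

\begin{theorem}\label{thm:cox}
Let $W$ be an irreducible finite reflection group of rank $\ell\geq2$, and let $\mA$ be a $k$-deformation of type $W$ with $k\geq2$. Let $d_i=mh$ if $k=2m$, and $d_i=mh+e_i$ if $k=2m+1$. Then
$$r(\mA)\geq\prod_{i=1}^\ell(d_i+1)\qquad\text{and}\qquad\beta(\mA)\geq\prod_{i=1}^\ell(d_i-1).$$
\begin{itemize}[noitemsep]
\item[(i)] If $W$ is a Weyl group, both bounds are attained by the $m$-Shi arrangement for $k=2m$, and by the $m$-Catalan arrangement for $k=2m+1$.
\item[(ii)] If $W$ has type $A$, $D$ or $E$, these are the only arrangements attaining the bound on $r(\mA)$, up to translations, dilations and the action of $W$.
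\item[(iii)] If $W$ has type $H_3$ or $H_4$, the bound on $r(\mA)$ is never attained. Equivalently, $\mA$ is never free.
\end{itemize}
\end{theorem}

Part (iii) says that the Coxeter multiarrangements of types $H_3$ and $H_4$ with constant multiplicity $k\geq2$ have no real free extension. Other free multiarrangements without free extensions were found in~\cite{Y10,HMW}. In types $B$ and $F_4$ and for dihedral groups, Theorem~\ref{thm:free} characterizes the case of equality, but we do not list the arrangements for which it occurs.

\begin{remark}
For $k=2m$, the module $D\Bm$ has a basis spanning a copy of the reflection representation~\cite{Y02}. By Lemma~\ref{lem:dim}, the parking algebra is then the quotient of $S$ by a system of parameters of degree $mh+1$ that carries this representation. Such a quotient is known as a parking space of $W$~\cite{Hai,ARR}. In type $A_{n-1}$ it is isomorphic to the permutation representation on the $m$-parking functions of length $n$. This is the reason for our terminology.
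\end{remark}

The two inequalities and part (i) follow from Theorems~\ref{thm:AY}, \ref{thm:Terao} and~\ref{thm:free}. For (ii) and (iii), we analyze condition (c) of Theorem~\ref{thm:free}. We normalize all roots to have the same length, and we set $T_{-\al}=-T_\al$. When $T_\al$ is an arithmetic progression, we denote its midpoint by $c_\al$.

\begin{lemma}\label{lem:A2}
Let $\mA$ be a $k$-deformation of type $A_2$ with $k\geq2$ and $b_2(\mA)=d_1d_2$. Let $\al,\al',\al''$ be roots with sum zero. Then $T_\al,T_{\al'},T_{\al''}$ are arithmetic progressions with the same difference $w$. The sum $c_\al+c_{\al'}+c_{\al''}$ is $0$ if $k$ is odd, and $\pm w/2$ if $k$ is even.
\end{lemma}

\begin{proof}
List the three sets in increasing order as $(x_i)$, $(y_j)$, $(z_l)$, with indices in $[0;k-1]$. The triple points of $\mA$ correspond to the elements of
$$U=\{(i,j,l)\mid x_i+y_j+z_l=0\}.$$
We have $b_2(\mA)=3k^2-|U|$. The product $d_1d_2$ is $9m^2$ or $(3m+1)(3m+2)$, so $|U|=\lceil3k^2/4\rceil$. This is the size of a middle rank of the poset $[0;k-1]^3$, in which $U$ is an antichain. By a theorem of Griggs~\cite{Gri}, the only antichains of maximum size in this poset are the middle ranks. Hence $U=\{(i,j,l)\mid i+j+l=\rho\}$ for an integer $\rho$ with $|\rho-3(k-1)/2|\leq1/2$.

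It follows that $x_{i+1}-x_i=y_{j+1}-y_j$ for all $i,j\in[0;k-2]$ such that $\rho-1-i-j\in[0;k-1]$. This includes the pairs with $i+j=k-2$ and, for $k\geq3$, those with $i+j=k-1$. So all gaps of $(x_i)$ and $(y_j)$ are equal to one number $w$. By symmetry, so are the gaps of $(z_l)$. The sum of the midpoints is then $(3(k-1)/2-\rho)w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cox}(ii)]
Suppose that $\mA$ attains the bound, so that condition (c) holds. Two roots that are neither orthogonal nor proportional define a flat of type $A_2$. Since $W$ is irreducible, Lemma~\ref{lem:A2} shows that all sets $T_\al$ are arithmetic progressions with the same difference. After a dilation this difference is $1$.

If $k=2m+1$, we translate $\mA$ so that $c_\al=0$ for the simple roots. We have $c_{\al+\al'}=c_\al+c_{\al'}$ whenever $\al,\al',\al+\al'$ are roots. By induction on the height, all midpoints are zero, and $\mA$ is the $m$-Catalan arrangement.

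If $k=2m$, we translate $\mA$ so that $c_\al=1/2$ for the simple roots. Now $c_{\al+\al'}=c_\al+c_{\al'}\pm1/2$. By induction on the height, the numbers $n_\al=c_\al-1/2$ are integers, and
$$n_\al+n_{\al'}\leq n_{\al+\al'}\leq n_\al+n_{\al'}+1\qquad\text{whenever }\al,\al',\al+\al'\in\Phi^+.$$
By a theorem of Shi~\cite{Shi87,Shi99}, these inequalities imply that there is an alcove of the affine Weyl group on which $n_\al<\al<n_\al+1$ for all $\al\in\Phi^+$. In each direction, $\mA$ consists of the $m$ affine reflection hyperplanes nearest to this alcove on either side. An element of the affine Weyl group carries this alcove to the fundamental alcove, and it carries $\mA$ to the $m$-Shi arrangement.
\end{proof}

For part (iii) we need to understand the flats of type $I_2(5)$. Let $\varphi=(1+\sqrt5)/2$ and $\psi=\varphi-1=1/\varphi$. For $i\in\ZZ/5\ZZ$, let $\al_i$ be the linear form on $\R^2$ given by the unit vector at angle $2\pi i/5$. Then
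\begin{equation}\label{eq:pent}
\al_{i-1}+\al_{i+1}=\psi\al_i,\qquad\al_{i-2}+\al_{i+2}=-\varphi\al_i.
\end{equation}
Each of the ten triples of directions occurs in exactly one of these relations.

\begin{lemma}\label{lem:pent}
Let $k\geq2$, and let $\mA$ consist of the lines $\al_i=s$, where $s$ runs through a $k$-term arithmetic progression with difference $1$ and midpoint $c_i$. If $b_2(\mA)\leq25k^2/4$, then $k=2$, and after a translation the five midpoints are equal to the same nonzero number.
\end{lemma}

\begin{proof}
Let $\tau$ be the number of concurrent triples of lines. Since $\sum_v\binom{n_v}2=10k^2$, we have
$$\tau=\sum_v\binom{n_v-1}2+\sum_v\binom{n_v-1}3,\qquad\sum_v\binom{n_v-1}2=10k^2-b_2(\mA)\geq\frac{15k^2}4.$$
Consider the three directions in one of the relations~\eqref{eq:pent}. As $\psi$ and $\varphi$ are irrational, all concurrent triples with these directions use the same line of direction $i$. So there are at most $k$ of them, and $\tau\leq10k$. It follows that $k=2$ and $\tau\geq15$.

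\smallskip\noindent\textbf{Claim:} No point lies on five lines.

If there were such a point, we would have $\tau\geq19$. Taking it as the origin, the lines are $\al_i=0$ and $\al_i=s_i$ with $s_i=\pm1$. The directions $i-j,i,i+j$ then give two concurrent triples if $s_{i-j}=-s_{i+j}$, and one otherwise. At most six of the ten pairs of indices have opposite signs, so $\tau\leq16$. This proves the claim.\smallskip

Let $c=\sum_ic_i$ and $a_i=c_{i-1}+c_{i+1}-\psi c_i$. Then $c-a_i=c_{i-2}+c_{i+2}+\varphi c_i$, and
\begin{equation}\label{eq:rec}
a_{i-1}+a_{i+1}+\varphi a_i=c\qquad\text{for all }i.
\end{equation}
The circulant map $(c_i)\mapsto(a_i)$ has a two-dimensional kernel, which consists of the translations. So the $a_i$ determine $\mA$ up to translation.

The directions $i-1,i,i+1$ give $2-|u|$ concurrent triples if $a_i=\pm\psi/2+u$ with $u\in\{-1,0,1\}$, and none otherwise. The directions $i-2,i,i+2$ give $2-|u'|$ concurrent triples if $c-a_i=\pm\varphi/2+u'$ with $u'\in\{-1,0,1\}$, and none otherwise. Let $\tau_i$ be the sum of these two counts, so that $\sum_i\tau_i\geq15$. If $\tau_i\geq3$, then both equations hold and $\tau_i=4-|u|-|u'|$. This happens for some $i$. After replacing $\mA$ by $-\mA$ if necessary, we are in one of two cases.

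\smallskip\noindent\textbf{Case 1}: $c\in\sqrt5/2+\ZZ$.

Here $\tau_i\geq3$ requires both signs to be $+$, so that $a_i=\psi/2+u_i$ and $u_i+u_i'=c-\sqrt5/2$. If $c\neq\sqrt5/2$, then no $\tau_i$ equals $4$, so all of them equal $3$. Then~\eqref{eq:rec} shows that $u_{i-1}+u_{i+1}+\varphi u_i$ is a nonzero integer for all $i$. This forces all $u_i$ to vanish, a contradiction.

So $c=\sqrt5/2$, and $\tau_i\geq3$ implies $a_i=\psi/2$. Since $\tau\geq15$, this holds for at least three indices, and two of them are consecutive. By~\eqref{eq:rec}, all $a_i$ equal $\psi/2$. These are the values given by $c_0=\cdots=c_4=1/(2\sqrt5)$, so the lemma holds in this case.

\smallskip\noindent\textbf{Case 2}: $c\in1/2+\ZZ$.

We first show that $a_i\in\pm\psi/2+\ZZ$ for all $i$. This is clear if all $\tau_i$ equal $3$. Otherwise some $\tau_i$ equals $4$, and by symmetry we may assume that $\tau_0=4$, $c=1/2$ and $a_0=-\psi/2$. Then~\eqref{eq:rec} gives $a_{-1}=1-a_1$ and $a_{\pm2}=\varphi(1/2-a_{\pm1})$, so any one of $a_1,\ldots,a_4$ determines the others. Some $j\neq0$ has $\tau_j\geq3$, which means that $a_j\in\{-\psi/2,\ \psi/2,\ 1+\psi/2\}$. Up to reversal, this leaves for $(a_1,a_2,a_3,a_4)$ the two possibilities
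$$\Big(-\frac\psi2,\ 1+\frac\psi2,\ -1-\frac\psi2,\ 1+\frac\psi2\Big)\qquad\text{and}\qquad\Big(\frac\psi2,\ \frac\psi2,\ -\frac\psi2,\ 1-\frac\psi2\Big),$$
and both have the stated form.

Write $a_i=s_i\psi/2+u_i$ with $s_i=\pm1$ and $u_i\in\ZZ$. Comparing the coefficients of $\psi$ in~\eqref{eq:rec} gives $u_i=-(s_{i-1}+s_{i+1})/2$. So the $a_i$ are the values given by $c_i=-s_i/2$. For these midpoints five lines pass through the origin, which contradicts the claim. Hence Case 2 does not occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cox}(iii)]
Suppose that $\mA$ attains the bound, so that condition (c) holds. This condition passes to every $\mA_X$, and $H_4$ has a flat of type $H_3$. So we may assume that $W$ has type $H_3$, and we take roots of length $1$.

The rotation subgroup of $W$ is the alternating group on five letters, and the reflections are the negatives of its fifteen double transpositions. Two double transpositions sharing a transposition have a product of order $3$, so the corresponding mirrors meet in a flat of type $A_2$. This relation connects all fifteen mirrors. By Lemma~\ref{lem:A2}, after a dilation all $T_\al$ are arithmetic progressions with difference $1$. A flat $X$ of type $I_2(5)$ has $d_1^X+d_2^X=5k$, so $b_2(\mA_X)=d_1^Xd_2^X\leq25k^2/4$, and Lemma~\ref{lem:pent} applies to $\mA_X$.

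Let $v_1,\ldots,v_6$ be unit vectors along the six axes through opposite vertices of the icosahedron. These axes are the flats of type $I_2(5)$. For $i\neq j$ we have $\langle v_i,v_j\rangle=C_{ij}/\sqrt5$ with $C_{ij}=\pm1$, and we set $C_{ii}=0$. Any two axes span a mirror, with unit root $\al_{ij}=\frac{\sqrt5}2\,v_i\times v_j$. Let $c_{ij}$ be the midpoint for $\al_{ij}$, and let $c_{ii}=0$. The matrix $(c_{ij})$ is antisymmetric.

Fix $i$. The vectors $C_{ij}v_j$, $j\neq i$, are the five vertices adjacent to $v_i$. So the roots $C_{ij}\al_{ij}$ form a regular pentagon in $v_i^\perp$. By Lemma~\ref{lem:pent}, there are a number $\kappa_i\neq0$ and a vector $y_i$ such that $C_{ij}c_{ij}=\kappa_i+\langle C_{ij}\al_{ij},y_i\rangle$ for all $j\neq i$. With $w_i=\frac{\sqrt5}2\,y_i\times v_i$, this reads
$$c_{ij}=\kappa_iC_{ij}+\langle w_i,v_j\rangle,$$
and it holds for $j=i$ as well.

Let $\sum_j\lambda_jv_j=0$ be a linear relation. Taking the inner product with $v_i$ gives $\sum_jC_{ij}\lambda_j=-\sqrt5\lambda_i$. By antisymmetry,
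$$0=\sum_{i,j}\lambda_i\lambda_jc_{ij}=-\sqrt5\sum_i\kappa_i\lambda_i^2.$$
The five vertices adjacent to $v_p$ have sum $\sqrt5\,v_p$. This relation gives $4\kappa_p+\sum_i\kappa_i=0$ for every $p$. Hence all $\kappa_p$ are equal, and therefore zero. This is a contradiction.
\end{proof}

\begin{remark}
The configuration found in Lemma~\ref{lem:pent} consists of the five sides and the five diagonals of a regular pentagon. It has $36=(h+1)^2$ regions, so the bound~\eqref{eq:bound} is attained in type $I_2(5)$ for $k=2$. The obstruction in type $H_3$ is that six such configurations cannot be fitted together.
\end{remark}

\begin{example}
Theorem~\ref{thm:free} also applies to non-constant multiplicities. Let $m_1,\ldots,m_n$ be positive integers with sum $M$, and consider the hyperplanes $x_i-x_j=s$ for $i<j$ and $s\in T_{i,j}\subset\R$. By~\cite{ANN}, the directions are free with exponents $M,\ldots,M$ if $|T_{i,j}|=m_i+m_j$ for all $i<j$. They are free with exponents $M+1,\ldots,M+n-1$ if $|T_{i,j}|=m_i+m_j+1$ for all $i<j$. So in these two cases the number of regions is at least
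$$(M+1)^{n-1}\qquad\text{and}\qquad(M+2)(M+3)\cdots(M+n),$$
wherever the hyperplanes are placed. The choices $T_{i,j}=[-m_i+1;m_j]$ and $T_{i,j}=[-m_i;m_j]$ give $(\mathbf m,\eps)$-arrangements in the sense of Bernardi and Goregaokar~\cite{BG}. Their Pak-Stanley labelings are bijective, and the matrix-tree theorem shows that they have exactly these numbers of regions. Hence they are minimizers.
\end{example}

\end{document}
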